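\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fuk}{\operatorname{Fuk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\CM}{\underline{\operatorname{CM}}}
\newcommand{\MF}{\underline{\operatorname{MF}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\bH}{\mathbb{H}}
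\newcommand{\bL}{\mathbb{L}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Indecomposable objects from closed geodesics]{Indecomposable objects of Fukaya categories from closed geodesics on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cho and Rho matched the closed geodesics on a pair of pants, equipped with indecomposable local systems, with the band-type maximal Cohen--Macaulay modules over $xyz=0$. We prove that closed geodesics with indecomposable local systems classify the indecomposable objects of the split-closed compact Fukaya category of every compact oriented hyperbolic surface or orbifold, with or without boundary, over any field. The proof stays on the symplectic side.

For a closed surface of genus at least two, we deduce that over the Novikov field every object is a direct sum of immersed curves with unitary local systems. This was known for spherical objects with nonzero Chern character. We also parametrize by closed geodesics the maximal Cohen--Macaulay modules over the cusp singularities mirror to these surfaces.
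\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Homological mirror symmetry identifies the split-closed Fukaya category of a surface $\Sigma$ (A-side) with a category of matrix factorizations (B-side):
$$
D^\pi\Fuk(\Sigma)\simeq \MF(W).
$$
Versions of this equivalence hold for punctured spheres \cite{AAEKO}, for closed surfaces of genus at least two \cite{Se,Ef}, and for spheres with three cone points \cite{CHL}. Their proofs compare generators, and so they do not describe an arbitrary object on either side.

For the pair of pants, Cho and Rho \cite[Theorem 1.1]{CR}, extending \cite{CJKR}, found a bijection between closed geodesics with an indecomposable local system and \textbf{band-type} indecomposable maximal Cohen--Macaulay modules over $\C[[x,y,z]]/(xyz)$. Their proof depends on the classification of these modules by Burban and Drozd \cite{BD}. They propose to reach other surfaces and orbifolds by first extending that classification on the B-side.

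We show that the A-side can be classified directly, for all compact hyperbolic surfaces and orbifolds at once. Let $\Fuk(\Sigma)$ be the $\Z_2$-graded compact Fukaya category over a field $K$, in Seidel's balanced version, which needs no Novikov parameter (Appendix \ref{app}). A closed geodesic $\gamma$ with a finite-rank local system $V$ defines an object $\cL(\gamma,V)$, which we call a \textbf{brane}. Closed geodesics are oriented and primitive. They may have self-intersections, and they may be boundary components.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a compact connected oriented hyperbolic surface or orbifold, closed or with geodesic boundary, and let $K$ be any field. Then $(\gamma,V)\mapsto\cL(\gamma,V)$ is a bijection
\begin{gather*}
\{\text{closed geodesics in $\Sigma$ with an indecomposable local system}\}/\cong\\
\overset{1:1}{\longleftrightarrow}\quad
\{\text{indecomposable objects of }D^\pi\Fuk(\Sigma)\}/\cong .
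\end{gather*}
Every object of $D^\pi\Fuk(\Sigma)$ is a finite direct sum of these, unique up to order and isomorphism.
\end{thm}

In particular, mapping cones and direct summands never lead outside the class of direct sums of branes. Over an algebraically closed field, the indecomposable objects form countably many one-parameter families: each is given by a closed geodesic, a rank and an eigenvalue. For the pair of pants, Theorem \ref{thm:main} recovers the bijection of Cho and Rho (Remark \ref{rmk:pants}).

\medskip\noindent
\textbf{Applications.}
The first application is the analogue of \cite[Theorem 1.1]{CR} for the mirrors of closed surfaces. For $g\ge2$, put $n=2g+1$ and
$$
A_n=\C[[x,y,z]]/(x^n+y^n+z^n-xyz).
$$
Let $G\cong\Z_n$ act by $\operatorname{diag}(\zeta,\zeta,\zeta^{-2})$, where $\zeta=e^{2\pi i/n}$. Write $\CM(A_n)$ for the stable category of maximal Cohen--Macaulay modules, and $\CM^G(A_n)$ for its equivariant version.

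\begin{thm}\label{thm:mirror}
The indecomposable objects of $\CM(A_n)$ correspond bijectively to closed geodesics with an indecomposable complex local system on the sphere $\mathbb{P}^1_{n,n,n}$ with three cone points of order $n$. The same holds for $\CM^G(A_n)$ and the closed surface of genus $g$.
\end{thm}

The second concerns the category $\sF(\Sigma)$ of Auroux and Smith \cite{AS}. It is defined over the complex Novikov field $\Lambda$, and its objects are unobstructed immersed closed curves with unitary local systems.

\begin{thm}\label{thm:novikov}
Let $\Sigma$ be a closed surface of genus at least two. Every object of $D^\pi\sF(\Sigma)$ is isomorphic to a finite direct sum of objects of $\sF(\Sigma)$.
\end{thm}

We also classify spherical objects with no condition on the Chern character (Corollary \ref{cor:spherical}).

\medskip\noindent
\textbf{Relation with other classifications.}
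Haiden, Katzarkov and Kontsevich \cite{HKK} classified the objects of graded Fukaya categories of punctured surfaces by curves, and Auroux and Smith \cite{AS} used their theorem in the $\Z_2$-graded split-closed setting. For smooth surfaces with boundary, the geometricity in Theorem \ref{thm:main} is therefore essentially known. That method uses a quiver model built from arcs, which a closed surface does not have.

For closed surfaces, Auroux and Smith \cite[Theorem 1.1]{AS} took up \cite[Problem 2]{HKK}. They proved that a spherical object with nonzero Chern character is a simple closed curve with a rank one local system. Their theorem is also the starting point of the recent computation of the derived Picard group by Wu and Zhang \cite{WZ}. Theorem \ref{thm:novikov} proves geometricity with neither hypothesis on the object. On the B-side, maximal Cohen--Macaulay modules over cusp singularities were classified algebraically by Drozd, Greuel and Kashuba \cite{DGK}. What Theorem \ref{thm:mirror} adds is the parametrization by geodesics.

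Two ideas in the proof come from other subjects. Lines in the hyperbolic plane compose as in the continuous cluster categories of Igusa and Todorov \cite{IT}. The way we locate points from the ranks of maps is modelled on the rectangle measures of persistence theory \cite{CSGO}. No result from either source is used.

We treat compact curves only, as does \cite[Theorem 1.1]{CR}. We do not classify objects of wrapped categories, and we do not give explicit matrices.

\subsection{Proof of main theorem}
We deduce Theorem \ref{thm:main} from two results of the later sections. Suppose first that $\Sigma=\Gamma\backslash\bH$ is closed, where $\bH$ is the hyperbolic plane. A lift $\ell\subset\bH$ of a closed geodesic is called an \textbf{axis}. For an object $X$, the Floer cohomology $h_X(\ell)$ of $\ell$ with $X$ is a finitely generated module over the group ring $K[t^{\pm1}]$ of the stabilizer of $\ell$. Let $T_\ell(X)$ be its torsion in odd degree. By Lemma \ref{lem:basic},
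\begin{equation}\label{eq:Tbrane}
T_\ell(\cL(\gamma,V))=\begin{cases}V&\text{if $\ell$ is a lift of $\gamma$,}\\0&\text{otherwise,}\end{cases}
\end{equation}
where $V$ is viewed as a module through its monodromy.

\medskip\noindent
\textbf{I. Every nonzero object has torsion} (Proposition \ref{prop:torsion}). If $X\ne0$, then $T_\ell(X)\neq0$ for some axis $\ell$.

\medskip\noindent
\textbf{II. Torsion gives direct summands} (Proposition \ref{prop:summand}). If $\ell$ lifts $\gamma$ and $V\neq 0$ is a direct summand of $T_\ell(X)$, then some composition $\cL(\gamma,V)\to X\to\cL(\gamma,V)$ is not nilpotent.

\medskip
The category $D^\pi\Fuk(\Sigma)$ is idempotent complete with finite-dimensional morphism spaces, so it is Krull--Schmidt. Let $V$ be indecomposable and suppose $\cL(\gamma,V)=X_1\oplus X_2$. By \eqref{eq:Tbrane} and $\Gamma$-equivariance, one of the two summands has $T_\ell=0$ for every axis $\ell$. It vanishes by I. Thus $\cL(\gamma,V)$ is indecomposable, and its non-nilpotent endomorphisms are invertible. By \eqref{eq:Tbrane}, it determines $\gamma$ and $V$.

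Conversely, let $X$ be indecomposable. By I, some $T_\ell(X)$ has an indecomposable summand $V$. By II, $\cL(\gamma,V)$ is a direct summand of $X$, hence isomorphic to $X$. This proves the closed case, with the explicit decomposition
\begin{equation}\label{eq:decomposition}
X\cong\bigoplus_\gamma\cL\big(\gamma,T_{\ell_\gamma}(X)\big)
\end{equation}
of any object $X$, where $\ell_\gamma$ is a lift of $\gamma$. The case with boundary follows by doubling (\S\ref{sec:boundary}). \qed

\section{Floer Modules of Axes and Their Computation}\label{sec:floer}

We define the modules $h_X(\ell)$ in \S\ref{sec:modules} and the maps between them in \S\ref{sec:boxes}. We then prove the three properties needed later: finiteness of ranks and continuity (\S\ref{sec:continuity}), and exactness (\S\ref{sec:exact}). Until \S\ref{sec:boundary}, $\Sigma=\Gamma\backslash\bH$ is closed.

\subsection{Floer modules}\label{sec:modules}
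A \textbf{line} is an unoriented complete geodesic in $\bH$. We identify it with its pair of endpoints in $\partial\bH$. An axis is an oriented line preserved by a hyperbolic element of $\Gamma$, and $\bar\ell$ denotes the axis $\ell$ with the opposite orientation. The stabilizer $\Gamma_\ell$ of an axis is infinite cyclic. We put $R_\ell=K[\Gamma_\ell]\cong K[t^{\pm1}]$.

A closed geodesic $\gamma$ is a $\Gamma$-orbit of axes. A local system $V$ on it is a $\Gamma$-equivariant family $(V_u)_{u\in\gamma}$ of finite-dimensional vector spaces, or equivalently the $R_\ell$-module $V_\ell$ for one $\ell\in\gamma$. We use three classical facts. Axes with a common endpoint lie on the same line. Axes are dense in the space of lines. Only finitely many axes of a given closed geodesic meet a given compact subset of $\bH$.

Lifting Floer theory to $\bH$ gives an $A_\infty$-category $\cE$ whose objects are the branes and the axes (Appendix \ref{app}). The branes span $\Fuk(\Sigma)$, and $\Gamma$ acts on $\cE$ fixing them. For axes $\ell,m$, write $C(\ell,m)$ for the morphism complex, which consists of finite sums of chords, and $H(\ell,m)$ for its cohomology. We have
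\begin{align}
\hom(\ell,\cL(\gamma,V))&=\bigoplus_{u\in\gamma}C(\ell,u)\otimes V_u,\label{eq:sum}\\
\hom(\cL(\gamma,V),Y)&=\big(V_\ell^*\otimes\hom(\ell,Y)\big)_{\Gamma_\ell}\qquad(\ell\in\gamma,\ Y\text{ a brane}).\label{eq:coinv}
\end{align}
The complex \eqref{eq:sum} is finitely generated and free over $R_\ell$, and its decomposition is compatible with the action of morphisms between axes. The subscript in \eqref{eq:coinv} denotes coinvariants, and this identity is compatible with the action of morphisms between branes.

We use the following standard properties of Floer theory on a surface.

\begin{enumerate}
\item[(F1)] If $\ell$ and $m$ are disjoint, then $H(\ell,m)=0$. If they cross, then $H(\ell,m)$ is one-dimensional, of parity given by the sign of the crossing. The space $H(\ell,\ell)=H^1_c(\ell;K)$ is one-dimensional and odd, with trivial $\Gamma_\ell$-action, and $H(\ell,\bar\ell)$ is one-dimensional and even. If $m$ crosses $\ell$ and $u\in\{\ell,\bar\ell\}$, then the product $H(m,u)\otimes H(\ell,m)\to H(\ell,u)$ is an isomorphism.
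\item[(F2)] Let $\ell_0,\dots,\ell_r$ be axes on distinct lines, moved slightly to remove triple points. Up to quasi-isomorphism, the directed subcategory that they span has the crossing points as a basis, and $\mu^k$ counts with signs the convex polygons whose sides lie on $\ell_{i_0},\dots,\ell_{i_k}$ in counterclockwise order $(i_0<\dots<i_k)$.
\item[(F3)] Each brane $Y$ has a cohomological unit, which also acts as the identity on the cohomology of $\hom(\ell,Y)$. There is a functional on $\Hom^1(Y,Y)$ such that the resulting pairing $\Hom^j(X,Y)\otimes\Hom^{1-j}(Y,X)\to K$ is perfect for every brane $X$.
\end{enumerate}

\begin{defn}
For a twisted complex $X$ of branes, the \textbf{Floer module} is $h_X(\ell)=H^*(\hom(\ell,X))$. This homological functor of $X$ extends to direct summands, and so to $D^\pi\Fuk(\Sigma)$. Its values are finitely generated $R_\ell$-modules. We write $T_\ell(X)$ for the torsion submodule of $h^1_X(\ell)$.
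\end{defn}

For a set $\cG$ of branes, let $\langle\cG\rangle$ be the thick subcategory that it generates. By the five lemma, a natural transformation of homological functors is an isomorphism on $\langle\cG\rangle$ if it is one on $\cG$ in both degrees. For example, the pairing in (F3) is perfect for every $X\in D^\pi\Fuk(\Sigma)$.

\begin{lemma}\label{lem:basic}
\textnormal{(1)} For $Y=\cL(\gamma,V)$ with $V\ne0$, the module $h_Y(\ell)$ has positive rank exactly when an axis of $\gamma$ crosses $\ell$. Moreover, \eqref{eq:Tbrane} holds.

\textnormal{(2)} For $\ell\in\gamma$ there is an exact sequence, natural in $X\in D^\pi\Fuk(\Sigma)$,
\begin{equation}\label{eq:uct}
0\to\big(V_\ell^*\otimes h^j_X(\ell)\big)_{\Gamma_\ell}\to\Hom^j(\cL(\gamma,V),X)\to\Hom_{R_\ell}\big(V_\ell,h^{j+1}_X(\ell)\big)\to0.
\end{equation}
\end{lemma}

\begin{proof}
(1) We have $h_Y(\ell)=\bigoplus_{u\in\gamma}H(\ell,u)\otimes V_u$. The group $\Gamma_\ell$ permutes freely the axes that cross $\ell$, so these contribute a free module. By (F1), the only other terms are $u=\ell$, which is odd, and $u=\bar\ell$, which is even.

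(2) For a twisted complex $X$, the complex $M=V_\ell^*\otimes\hom(\ell,X)$ is free over $R_\ell$. Take the long exact sequence of $0\to M\xrightarrow{t-1}M\to M_{\Gamma_\ell}\to0$ and use \eqref{eq:coinv}. By naturality the result passes to direct summands.
\end{proof}

For the rest of \S\ref{sec:floer} and \S\ref{sec:support}, fix an object $X$ and a finite set $\cG$ of branes with $X\in\langle\cG\rangle$. Write $h=h_X$. An axis is \textbf{generic} if its line is not a lift of a geodesic occurring in $\cG$. Generic axes are dense, because the excluded lines are locally finite. Gradings are ignored unless they are mentioned.

\subsection{Boxes}\label{sec:boxes}
We read $\partial\bH$ clockwise. A triple $(\ell,m,u)$ of lines is \textbf{positive} if its six endpoints are distinct and occur in the cyclic order $\ell,m,u,\ell,m,u$. For lines in general position, this says that they bound a triangle with sides $\ell,m,u$ in counterclockwise order.

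If $\ell$ and $m$ cross, a generator of $H(\ell,m)$ induces a map
$$
\phi_{\ell m}:h(m)\to h(\ell).
$$
It is defined up to a nonzero scalar, and identities between these maps are understood in that sense. Suppose that $\ell,m,u$ lie on distinct lines and that $m$ crosses both $\ell$ and $u$. By (F1) and (F2),
\begin{equation}\label{eq:rule}
\phi_{\ell m}\phi_{mu}=\begin{cases}\phi_{\ell u}&\text{if $(\ell,m,u)$ is positive,}\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{defn}
A \textbf{box} is an ordered pair $Q=(\ell,m)$ of crossing axes, and its \textbf{rank} is $\rk Q=\rk\phi_{\ell m}$. Name the endpoints $m=\{a,c\}$ and $\ell=\{b,d\}$ so that $a,b,c,d$ are in clockwise order. We also write $Q=[a,b]\times[c,d]$ for the compact set of lines with one endpoint in each of these two arcs. The box is generic if $\ell$ and $m$ are.
\end{defn}

A line $u$ lies in the interior of $Q$ exactly when $(\ell,m,u)$ is positive. By density of axes, every line lies in the interior of arbitrarily small boxes. If $Q'=(\ell',m')$ lies in the interior of $Q$, then \eqref{eq:rule} gives
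\begin{equation}\label{eq:monotone}
\phi_{\ell'm'}=\phi_{\ell'\ell}\,\phi_{\ell m}\,\phi_{mm'},\qquad\text{and hence}\qquad\rk Q'\le\rk Q.
\end{equation}

For axes $\ell_k$ and a line $p$, write $\ell_k\searrow p$ if the two endpoints of $\ell_k$ lie just after those of $p$ and converge to them strictly monotonically. Every line is such a limit of generic axes. The triples $(p,\ell_{k+1},\ell_k)$ are positive, and the maps $\phi_{\ell_{k+1}\ell_k}$ make $h(\ell_k)$ a direct system.

\subsection{Finite rank and continuity}\label{sec:continuity}

\begin{lemma}\label{lem:finite}
Every box has finite rank.
\end{lemma}

\begin{proof}
Let $X=\cL(\gamma,V)$ first. The map $\phi_{\ell m}$ preserves the decomposition \eqref{eq:sum}. It vanishes on the term of $u\in\gamma$ unless $u$ lies in the compact set $Q=(\ell,m)$. There are only finitely many such $u$.

The assertion passes to shifts and direct summands, so it remains to treat an exact triangle $X'\to X\to X''$ in which it holds for $X'$ and $X''$. Choose an axis $n$ with $(\ell,n,m)$ positive, so that $\phi_{\ell m}=\phi_{\ell n}\phi_{nm}$. A subspace of finite codimension in $h_X(m)$ maps to zero in $h_{X''}(n)$. Its image in $h_X(n)$ therefore comes from $h_{X'}(n)$. But $h_{X'}(n)$ has finite-dimensional image in $h_{X'}(\ell)$, and hence in $h_X(\ell)$.
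\end{proof}

\begin{lemma}\label{lem:continuity}
If $\ell$ is any axis and $\ell_k\searrow\ell$, then the maps $\phi_{\ell\ell_k}$ induce an isomorphism
$$
\varinjlim_k h(\ell_k)\xrightarrow{\ \cong\ }h(\ell).
$$
\end{lemma}

\begin{proof}
Since $(\ell,\ell_{k+1},\ell_k)$ is positive, we can scale the generators of $H(\ell,\ell_k)$ to be compatible with the direct system. We obtain a natural transformation of homological functors of $X$. By \eqref{eq:sum}, it suffices to show for each axis $u$ that $H(\ell_k,u)\to H(\ell,u)$ is an isomorphism for all large $k$. If $u$ is disjoint from $\ell$, both sides vanish for large $k$. If $u$ crosses $\ell$, then $(\ell,\ell_k,u)$ is positive for large $k$. If $u\in\{\ell,\bar\ell\}$, this is the last statement of (F1).
\end{proof}

\subsection{Exactness}\label{sec:exact}
The cone of a crossing should be the pair of lines obtained by smoothing it. Those lines are not axes, so we approximate them.

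\begin{lemma}\label{lem:exact}
Let $(\ell,m)=[a,b]\times[c,d]$ be a generic box. Choose axes $n_k\searrow\{b,c\}$ and $n'_k\searrow\{d,a\}$. Then $\ker\phi_{\ell m}$ is the increasing union of the subspaces
$$
\im\phi_{mn_k}+\im\phi_{mn'_k}\subset h(m).
$$
\end{lemma}

\begin{proof}
Let $Z$ be the twisted complex $\{\ell\to m\}$ defined by a generator of $H(\ell,m)$, with a shift if necessary. Write $h(Z)$ and $H(Z,u)$ for the cohomology of morphisms out of $Z$. The sequence $h(Z)\to h(m)\to h(\ell)$ is exact.

The axes $n_k,n'_k$ cross $m$ and are disjoint from $\ell$. Hence $H(Z,n_k)\cong H(m,n_k)$ is one-dimensional, and likewise for $n'_k$. The triples $(m,n_{k+1},n_k)$ and $(m,n'_{k+1},n'_k)$ are positive. Suitably scaled generators therefore give a natural map
\begin{equation}\label{eq:cone}
\varinjlim_k\big(h(n_k)\oplus h(n'_k)\big)\longrightarrow h(Z),
\end{equation}
whose composition with $h(Z)\to h(m)$ is given by $\phi_{mn_k}$ and $\phi_{mn'_k}$. We show that \eqref{eq:cone} is an isomorphism.

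It is enough to check this on $\cG$. So let $u$ be an axis of a geodesic in $\cG$, and let $k$ be large. Writing $n=n_k$ and $n'=n'_k$, we must show that
\begin{equation}\label{eq:coneu}
H(n,u)\oplus H(n',u)\longrightarrow H(Z,u)
\end{equation}
is an isomorphism. By genericity, $u$ has no endpoint in $\{a,b,c,d\}$, and we may use (F2). The complex of morphisms from $Z$ to $u$ is $C(m,u)\oplus C(\ell,u)$, and its differential counts triangles $(\ell,m,u)$. On $H(n,u)$, the map \eqref{eq:coneu} counts triangles $(m,n,u)$ in the first component and quadrilaterals $(\ell,m,n,u)$ in the second. The same holds for $n'$.

Draw $a,b,c,d$ at the north, east, south and west of a disc, and draw lines as chords. Then $m$ is vertical, $\ell$ is horizontal, $n$ cuts off the southeast arc, and $n'$ cuts off the northwest arc. Put
$$
I_1=(a,b),\qquad I_2=(b,c),\qquad I_3=(c,d),\qquad I_4=(d,a).
$$
The half-turn exchanges $n$ and $n'$. Up to this symmetry, there are five positions for the endpoints of $u$.

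\emph{Case 1: both in one arc.} Then $u$ crosses none of $\ell,m,n,n'$, and both sides of \eqref{eq:coneu} vanish.

\emph{Case 2: in $I_1$ and $I_3$.} Then $u$ crosses only $\ell$ and $m$. The triple $(\ell,m,u)$ is positive, so $H(Z,u)=0$. Again both sides vanish.

\emph{Case 3: in $I_2$ and $I_3$.} Then $u$ crosses only $m$ and $n$. Both sides are one-dimensional, and the triangle $(m,n,u)$ gives an isomorphism.

\emph{Case 4: in $I_1$ and $I_2$.} Then $u$ crosses only $\ell$ and $n$. Both sides are one-dimensional. There is exactly one quadrilateral with sides $\ell,m,n,u$ in counterclockwise order: starting at $u\cap\ell$, it runs west along $\ell$, south along $m$, northeast along $n$, and back along $u$. It gives an isomorphism.

\emph{Case 5: in $I_2$ and $I_4$.} Then $u$ crosses all four lines. The triple $(\ell,m,u)$ is not positive, so $H(Z,u)$ has basis $m\cap u$, $\ell\cap u$. Both $(m,n,u)$ and $(m,n',u)$ are positive. The counterclockwise quadrilateral $(\ell,m,n,u)$ exists exactly when $u$ meets $\ell$ east of $m$. The quadrilateral $(\ell,m,n',u)$ exists exactly when $u$ meets $\ell$ west of $m$. Up to the order of its columns, the matrix of \eqref{eq:coneu} is therefore
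$\left(\begin{smallmatrix}\pm1&\pm1\\ \pm1&0\end{smallmatrix}\right)$,
which is invertible.
\end{proof}

\section{Closed Geodesics from Floer Modules}\label{sec:support}

We attach to $X$ a $\Gamma$-invariant set of lines. We show that it is nonempty (\S\ref{sec:nonempty}) and that it consists of lifts of closed geodesics (\S\ref{sec:discrete}). Each of these lifts carries torsion (\S\ref{sec:torsion}).

\begin{defn}
The \textbf{support} $S(X)$ is the set of lines $p$ such that every box containing $p$ in its interior has positive rank.
\end{defn}

\subsection{Existence of a line in the support}\label{sec:nonempty}

\begin{lemma}\label{lem:nonempty}
If $X\ne0$, then $S(X)\neq\emptyset$.
\end{lemma}

\begin{proof}
Some brane in $\cG$ has a nonzero morphism of some degree to $X$. By \eqref{eq:uct}, $h(\ell_0)\ne0$ for some axis $\ell_0$. By Lemma \ref{lem:continuity}, $\phi_{\ell_0m}\ne0$ for some generic $m$. Choose a generic $\ell$ with $(\ell_0,\ell,m)$ positive. By \eqref{eq:rule}, the generic box $(\ell,m)$ has positive rank.

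We now bisect. Measure arcs by angle in a disc model of $\bH$.

\emph{Claim.} Let $I\times J$ be a generic box of positive rank, and let $\epsilon>0$. There is a generic box $I'\times J'$ of positive rank such that $I'\subset I$, $|I'|\le\frac23|I|$, and $J'$ lies in the $\epsilon$-neighbourhood of $J$.

Write the box as $(\ell,m)=[a,b]\times[c,d]$. Choose a generic axis $\ell'=\{e,d'\}$ with $e$ close to the midpoint of $[a,b]$ and $d'$ slightly after $d$. If $\phi_{\ell'm}\ne0$, then $(\ell',m)=[a,e]\times[c,d']$ is the required box.

Otherwise, take $x\in h(m)$ with $\phi_{\ell m}x\ne0$, and apply Lemma \ref{lem:exact} to the box $(\ell',m)$. It gives
$$
x=\phi_{mn}y+\phi_{mn'}y',
$$
where $n=\{e^+,c^+\}$ and $n'=\{d'^+,a^+\}$ are generic axes, and a superscript $+$ denotes a point slightly after the given one. Since $d'^+\notin[c,d]$, the triple $(\ell,m,n')$ is not positive, and $\phi_{\ell m}\phi_{mn'}=0$. Hence $\phi_{\ell n}y\ne0$, and $(\ell,n)=[e^+,b]\times[c^+,d]$ is the required box. This proves the claim.

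The two arcs of a box play symmetric roles. Apply the claim to them alternately, with numbers $\epsilon_k$ whose sum is less than a third of the distance between the two initial arcs. The two sequences of arcs converge to two distinct points, which are the endpoints of a line $p$. Any box with $p$ in its interior contains one of our boxes in its interior. By \eqref{eq:monotone}, it has positive rank. Thus $p\in S(X)$.
\end{proof}

\subsection{Discreteness of the support}\label{sec:discrete}

\begin{lemma}\label{lem:discrete}
The interior of a box $Q$ contains at most $\rk Q$ lines of $S(X)$. Every line of $S(X)$ is the line of an axis.
\end{lemma}

\begin{proof}
Let $Q=(\ell,m)=[a,b]\times[c,d]$, with both arcs ordered clockwise. Let $p_1,\dots,p_N$ be distinct lines of $S(X)$ in its interior, numbered in lexicographic order. Choose boxes
$$
Q_i=(\ell_i,m_i)=[a_i,b_i]\times[c_i,d_i]
$$
in the interior of $Q$, with $p_i$ in the interior of $Q_i$. Take them so small that for $i>j$ we have $a_i>b_j$ or $c_i>d_j$. The triple $(\ell_j,\ell,m_i)$ is positive exactly when $a_i<b_j$ and $c_i<d_j$. So it is positive for $i=j$, and it is not positive for $i>j$.

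Choose $x_i\in h(m_i)$ with $\phi_{\ell_im_i}x_i\ne0$, and put $y_i=\phi_{\ell m_i}x_i$. By \eqref{eq:rule},
$$
y_i\in\im\phi_{\ell m},\qquad\phi_{\ell_i\ell}\,y_i\ne0,\qquad\phi_{\ell_j\ell}\,y_i=0\quad(i>j).
$$
The $y_i$ are therefore linearly independent, and $N\le\rk Q$.

By Lemma \ref{lem:finite}, $S(X)$ is locally finite in the space of lines. Hence only finitely many of its lines meet a compact fundamental domain $F$ of $\Gamma$. A line $p\in S(X)$ meets $gF$ for infinitely many $g\in\Gamma$. For these $g$, the lines $g^{-1}p$ belong to $S(X)$ and meet $F$, so infinitely many of them coincide. The stabilizer of $p$ is thus infinite, and it contains a hyperbolic element.
\end{proof}

\subsection{Torsion along the support}\label{sec:torsion}

\begin{prop}\label{prop:torsion}
If $X\neq0$, then $T_\ell(X)\ne0$ for some axis $\ell$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:nonempty} and \ref{lem:discrete}, there is an axis $\ell$ whose line lies in $S(X)$. Choose $\ell_k\searrow\ell$. For each axis $m$ crossing $\ell$, put
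$$
N_m=\im\phi_{\ell m}\subset h(\ell).
$$
For large $k$, the box $(\ell_k,m)$ contains $\ell$ in its interior. Hence $\im\phi_{\ell_km}$ is nonzero, and it is finite-dimensional by Lemma \ref{lem:finite}. By \eqref{eq:rule}, each of these images surjects onto the next. Their direct limit is therefore nonzero and finite-dimensional. By Lemma \ref{lem:continuity}, it is $N_m$.

Given $m$ and $m'$, there is an axis $m''$ in the interiors of both $(\ell,m)$ and $(\ell,m')$: take its endpoints just before those of $\ell$. Then $N_{m''}\subset N_m\cap N_{m'}$. So a subspace $N_m$ of least dimension is contained in all the others, and
$$
N=\bigcap_m N_m
$$
is a nonzero finite-dimensional graded subspace. Since $\Gamma_\ell$ permutes the axes $m$, it preserves $N$. Thus $N$ consists of torsion elements.

It remains to arrange that $N$ has a nonzero odd part. Lemma \ref{lem:continuity} identifies both $h(\ell)$ and $h(\bar\ell)$ with $\varinjlim h(\ell_k)$. The resulting isomorphism matches their subspaces $N_m$. It is odd, because $H(\ell,\ell_k)$ and $H(\bar\ell,\ell_k)$ have opposite parities. Hence $T_\ell(X)\ne0$ or $T_{\bar\ell}(X)\ne0$.
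\end{proof}

\section{Direct Summands from Torsion}

We prove step II in \S\ref{sec:split}. This finishes the closed case of Theorem \ref{thm:main}, from which we deduce the case with boundary in \S\ref{sec:boundary}.

\subsection{Splitting off a brane}\label{sec:split}

\begin{prop}\label{prop:summand}
Let $Y=\cL(\gamma,V)$ and $\ell\in\gamma$. Suppose that $V_\ell$ is a nonzero direct summand of $T_\ell(X)$. Then there are morphisms $f:Y\to X$ and $g:X\to Y$ such that $gf$ is not nilpotent.
\end{prop}

\begin{proof}
The sequence \eqref{eq:uct} with $j=0$ gives a surjection
$$
\Hom^0(Y,X)\longrightarrow\Hom_{R_\ell}\big(V_\ell,h^1_X(\ell)\big).
$$
The dual of \eqref{eq:uct} with $j=1$, together with (F3), gives a surjection
$$
\Hom^0(X,Y)\cong\Hom^1(Y,X)^*\longrightarrow\Hom_{R_\ell}\big(h^1_X(\ell),V_\ell\big).
$$
Both are natural in $X$. By Yoneda's lemma, they have the form $f\mapsto f_*\theta$ and $g\mapsto\varepsilon g_*$ for fixed $R_\ell$-linear maps $\theta:V_\ell\to h^1_Y(\ell)$ and $\varepsilon:h^1_Y(\ell)\to V_\ell$.

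Since $R_\ell$ is a principal ideal domain, $T_\ell(X)$ is a direct summand of $h^1_X(\ell)$, and hence so is $V_\ell$. Lift its inclusion to $f$ and its projection to $g$. Then
$$
\varepsilon\,(gf)_*\,\theta=\id_{V_\ell}.
$$
So $\theta$ is injective. Its image lies in $T_\ell(Y)$, which has the same dimension as $V_\ell$ by \eqref{eq:Tbrane}. Therefore $\theta(V_\ell)=T_\ell(Y)$, and $(gf)_*$ is an injective endomorphism of this nonzero space.
\end{proof}

\subsection{Case with boundary}\label{sec:boundary}
Suppose that $\Sigma$ has geodesic boundary, and let $\widehat\Sigma$ be its double. Then $D^\pi\Fuk(\Sigma)$ is the thick subcategory of $D^\pi\Fuk(\widehat\Sigma)$ generated by the branes in $\Sigma$ (Appendix \ref{app}). By the closed case, it suffices to show that a nonzero brane $Y=\cL(\gamma,V)$ in this subcategory has $\gamma\subset\Sigma$.

Let $\ell$ lift a component of $\partial\Sigma$. No geodesic in $\Sigma$ crosses the boundary, so $h_X(\ell)$ is torsion for every generator $X$, and hence for $X=Y$. By Lemma \ref{lem:basic}(1), $\gamma$ does not cross $\partial\Sigma$. Thus $\gamma$ lies either in $\Sigma$ or in $\widehat\Sigma\setminus\Sigma$. In the second case, for $m\in\gamma$ we have $h_X(m)=0$ for every generator $X$. Then $h_Y(m)=0$, contrary to \eqref{eq:Tbrane}. This completes the proof of Theorem \ref{thm:main}.

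\section{Applications}

We pass to the B-side in \S\ref{sec:mirror}, treat the Novikov field in \S\ref{sec:novikov}, and describe spherical objects in \S\ref{sec:spherical}.

\subsection{Maximal Cohen--Macaulay modules}\label{sec:mirror}

\begin{lemma}\label{lem:generation}
Let $Y$ be a finite direct sum of nonzero branes such that every closed geodesic crosses one of them. If the $A_\infty$-algebra $\hom(Y,Y)$ is homologically smooth, then $\langle Y\rangle=D^\pi\Fuk(\Sigma)$.
\end{lemma}

\begin{proof}
A module with finite-dimensional cohomology over a smooth algebra is perfect. Apply this to $\hom(Y,X)$ for any object $X$. We obtain $X'\in\langle Y\rangle$ and a morphism $X'\to X$ whose cone $X''$ satisfies $\Hom^*(Y,X'')=0$. By Lemma \ref{lem:basic}, every nonzero brane receives a nonzero morphism of some degree from $Y$. By Theorem \ref{thm:main}, $X''$ is a direct sum of branes. Hence $X''=0$.
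\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
Take $K=\C$, and let $\bL$ be the Seidel Lagrangian in $\mathbb{P}^1_{n,n,n}$. View the orbifold as the double of a hyperbolic triangle. Then $\bL$ is represented by the closed geodesic that joins the feet of the altitudes in both copies. Its complement consists of discs with at most one cone point each, so every closed geodesic crosses $\bL$. The same holds for its preimage $\widetilde\bL$ in the cyclic $n$-fold cover of genus $g$.

We use two known results. First, Seidel \cite{Se} for $g=2$ and Efimov \cite{Ef} for $g\ge3$ proved that $\hom(\bL,\bL)$ is quasi-isomorphic to the $\Z_2$-graded endomorphism algebra of the residue field in $\CM(A_n)$. They also identify $\hom(\widetilde\bL,\widetilde\bL)$ with its crossed product by $G$. This is the endomorphism algebra in $\CM^G(A_n)$ of the sum of all twists of the residue field by characters of $G$. Second, since the singularity is isolated, these objects split-generate the idempotent complete categories $\CM(A_n)$ and $\CM^G(A_n)$, and their endomorphism algebras are homologically smooth. This is due to Dyckerhoff \cite{Dy}; see \cite{PV} for the equivariant version.

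Thus $\langle\bL\rangle\simeq\CM(A_n)$ and $\langle\widetilde\bL\rangle\simeq\CM^G(A_n)$. By Lemma \ref{lem:generation}, these are the whole split-closed Fukaya categories. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{remark}\label{rmk:pants}
Let $\Sigma$ be the pair of pants. The mirror equivalence of \cite{AAEKO,CHL}, in the form \cite[Theorem 2.3]{CR}, embeds $D^\pi\Fuk(\Sigma)$ in the category of matrix factorizations of $xyz$ over $\C[x,y,z]$. It sends $\bL$ to the residue field at the origin. The objects supported at the origin form the thick subcategory generated by that field. Completion identifies it with the stable category of maximal Cohen--Macaulay modules that are locally free on the punctured spectrum (see \cite{Or}). The indecomposable objects there are the band-type modules.

The image of an indecomposable brane has finite-dimensional endomorphisms, so it is supported at a single point. That point is the origin exactly when the brane has nonzero Floer cohomology with $\bL$, that is, when its geodesic is not a boundary component. Theorem \ref{thm:main} thus gives a bijection between band-type modules and non-boundary closed geodesics with an indecomposable local system. These are the geodesics that survive in the metric with three cusps, so we recover \cite[Theorem 1.1]{CR} without the classification in \cite{BD}.
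\end{remark}

\subsection{Immersed curves over the Novikov field}\label{sec:novikov}
Let $\Sigma$ be a closed surface of genus $g\ge2$, and let $K=\Lambda$, an algebraically closed valued field with parameter $q$. In $\sF(\Sigma)$, a disc has weight $q^{\text{area}}$, and a local system is \emph{unitary} if its monodromy preserves the valuation. We use three results from \cite{AS}.
\begin{itemize}
\item An unobstructed curve lifts to embedded lines in $\bH$ (Lemma 2.2 there).
\item It can be moved through unobstructed curves so as to sweep any given real area (Lemma 2.8).
\item An $A_{2g}$-chain of simple closed curves, with trivial local systems, split-generates $D^\pi\sF(\Sigma)$ (Proposition 2.15).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:novikov}]
By Moser's theorem and a rescaling of the exponents of $q$, we may use the hyperbolic area form. By \eqref{eq:GB}, after rescaling each chord by a power of $q$, a rigid disc with $k$ inputs has weight
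$$
q^{(k-2)\pi}\,q^{\int\kappa},
$$
where $\int\kappa$ is the total geodesic curvature of its boundary. The first factor does not change the cohomological category of twisted complexes or its thick subcategories: it is compensated by multiplying each twisting differential by $q^{-\pi}$. We drop it. The second factor is trivial along geodesics.

So geodesics with unitary local systems span a common full subcategory of $\sF(\Sigma)$ and $\Fuk(\Sigma)$. It split-generates $D^\pi\sF(\Sigma)$, which therefore becomes a thick subcategory of $D^\pi\Fuk(\Sigma)$. By Theorem \ref{thm:main}, its indecomposable objects have the form $\cL(\gamma,V)$, where $V$ is a Jordan block whose eigenvalue may have nonzero valuation. Fix such an object. We must find an isomorphic object of $\sF(\Sigma)$.

Fix $\ell\in\gamma$, and call the closed geodesics other than $\gamma$ and its reverse, together with their axes, \emph{admissible}. Choose an $A_{2g}$-chain $\cG$ of admissible geodesics, so that $\langle\cG\rangle=D^\pi\sF(\Sigma)$. Let $L$ be an unobstructed curve obtained from $\gamma$ by sweeping area $s$, and let $\lambda$ be its $\Gamma_\ell$-invariant lift. By the Gauss--Bonnet formula, the factor $q^{\int\kappa}$ along $L$ is parallel transport in a rank one local system $P$ with monodromy $q^{\pm s}$.

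\emph{Step 1: finiteness.} Consider rigid discs with one side on $\lambda$ and $k$ sides on axes of given admissible geodesics. Their corners span geodesic $(k+1)$-gons whose sides stay within bounded distance of $\ell$ and of these axes. Such polygons are uniformly thin, so the side near $\ell$ lies within a bounded distance of the other $k$ axes. Modulo $\Gamma_\ell$, only finitely many of the relevant axes come within that distance of $\ell$. Each does so along a bounded segment, since it shares no endpoint with $\ell$. Hence the side on $\lambda$ has bounded length.

By \eqref{eq:GB} the area is bounded, and so there are finitely many such discs modulo $\Gamma_\ell$. We can therefore define $H(\lambda,m)$ for admissible $m$, and $h_X(\lambda)$ for $X\in\langle\cG\rangle$, by unweighted counts as before.

\emph{Step 2: comparison of $\lambda$ and $\ell$.} A compactly supported isotopy makes $\lambda$ agree with $\ell$ on as large a compact set as we like. Thus the groups $H(\lambda,m)$ and their products with morphisms between admissible axes obey the same rules as for $\ell$. In particular, the proof of Lemma \ref{lem:continuity} gives $h_X(\lambda)\cong\varinjlim h_X(\ell_k)$ for $X\in\langle\cG\rangle$ and admissible $\ell_k\searrow\ell$.

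For an admissible $m$ crossing $\ell$, consider the one-dimensional space
$$
D_m=\Hom\big(H(\ell,m),H(\lambda,m)\big).
$$
If $(\ell,m',m)$ is positive, multiplication by a generator of $H(m',m)$ identifies $D_{m'}$ with $D_m$. These identifications are compatible by associativity, and any two axes $m$ have a common such $m'$. So all the $D_m$ are identified with one space $D$, on which $\Gamma_\ell$ acts. It acts by a rational scalar, since all the counts are integers. The two direct limit descriptions give an isomorphism of graded $R_\ell$-modules
$$
h_X(\ell)\otimes D\longrightarrow h_X(\lambda),\qquad(x\circ\xi)\otimes\delta\longmapsto x\circ\delta(\xi),
$$
where $x\in h_X(m)$, $\xi\in H(\ell,m)$ and $\delta\in D_m$. It is natural in $X\in\langle\cG\rangle$.

\emph{Step 3: identification.} Choose $s$ so that the monodromy of $P$ has the same valuation as the eigenvalue of $V$. Then $U=V\otimes D\otimes P^{-1}$ is a Jordan block with eigenvalue of valuation zero, so it is unitary in a Jordan basis. Let $Y=(L,U)\in\sF(\Sigma)$. We have
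$$
\hom(Y,X)=\big((U\otimes P)^*\otimes\hom(\lambda,X)\big)_{\Gamma_\ell}
$$
for twisted complexes $X$ on $\cG$. By Step 2, the sequence \eqref{eq:uct} holds on $\langle\cG\rangle$ with $Y$ in place of $\cL(\gamma,V)$ and with the same outer terms.

Since $Y\in\langle\cG\rangle$, Yoneda's lemma shows that the surjection in degree zero has the form $f\mapsto f_*\theta$ for some $\theta:V_\ell\to h^1_Y(\ell)$. Take $X=\cL(\gamma,V)$. The split inclusion $V_\ell\subset h^1_X(\ell)$ factors through $\theta$, so $V_\ell$ is a direct summand of $T_\ell(Y)$. By \eqref{eq:decomposition}, $Y\cong\cL(\gamma,V)\oplus Y'$. The two exact sequences give
$$
\dim\Hom^*(Y,X)=\dim\Hom^*(\cL(\gamma,V),X)\qquad\text{for all }X\in\langle\cG\rangle.
$$
Taking $X=Y'$ shows that $Y'=0$.
\end{proof}

\subsection{Spherical objects}\label{sec:spherical}
An object $X$ is \textbf{spherical} if $\Hom^*(X,X)\cong H^*(S^1;K)$.

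\begin{cor}\label{cor:spherical}
Suppose that $\Sigma$ has no cone points. The spherical objects of $D^\pi\Fuk(\Sigma)$ are exactly the simple closed geodesics with a rank one local system. If $\Sigma$ is closed, every spherical object of $D^\pi\sF(\Sigma)$ is an immersed curve homotopic to a simple closed curve, with a rank one unitary local system.
\end{cor}

\begin{proof}
A spherical object is indecomposable, so it is a brane $Y=\cL(\gamma,V)$. Fix $\ell\in\gamma$. Since there are no cone points, $\bar\ell\notin\gamma$. Let $N$ be the number of $\Gamma_\ell$-orbits of axes of $\gamma$ that cross $\ell$. By \eqref{eq:uct} and the proof of Lemma \ref{lem:basic}(1),
$$
\dim\Hom^*(Y,Y)=2\dim\End_{R_\ell}(V_\ell)+N(\dim V_\ell)^2.
$$
This equals $2$ exactly when $N=0$ and $\dim V_\ell=1$. The last assertion follows from the proof of Theorem \ref{thm:novikov}, which preserves the homotopy class and the rank.
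\end{proof}

The curve in the last assertion cannot always be embedded: Auroux and Smith \cite{AS} give spherical objects with zero Chern character that are not simple closed curves with unitary local systems.

\appendix

\section{The Fukaya Category and Its Lift}\label{app}

We fix our model and explain how \eqref{eq:sum}, \eqref{eq:coinv} and (F1)--(F3) arise. The analytic foundations are quoted from \cite[Chapter II]{S08}. For surfaces, immersed curves, local systems and orbifolds, see \cite{Ab,Se,AS,CHL}.

\subsection{Objects and operations}
Let $\Sigma=\Gamma\backslash\bH$ be closed. Fix a spin structure on the domain of each closed geodesic; changing it multiplies the monodromy by $-1$. If a geodesic passes through a cone point, replace it by a small exact push-off that avoids the cone points, keeping the same names for its lifts. Choose consistent Floer and perturbation data on $\Sigma$, and lift them to $\bH$.

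Let $C(\ell,m)$ have as a basis the Hamiltonian chords from $\ell$ to $m$. The group $\Gamma$ acts freely on chords, because $\Gamma_\ell$ acts freely on $\ell$. For each pair of closed geodesics there are finitely many orbits. The operations count rigid discs in $\bH$ with signs. Since the boundary conditions are embedded lines in a plane, there is no bubbling.

For a rigid disc $v$ with inputs $x_1,\dots,x_k$, output $x_0$ and boundary on arbitrary unobstructed curves, the Gauss--Bonnet formula gives
\begin{equation}\label{eq:GB}
\operatorname{area}(v)=(k-2)\pi+\alpha(x_0)-\sum_{i=1}^k\alpha(x_i)+\int_{\partial v}\kappa .
\end{equation}
Here $\kappa$ is the geodesic curvature, and $\alpha(x)$ depends only on the $\Gamma$-orbit of the chord $x$. For an unperturbed polygon it is an angle; with perturbations, area means topological energy. The last term vanishes on geodesics, and on exact push-offs it can be absorbed into $\alpha$. This is Seidel's balancing condition \cite{Se} for the Levi-Civita connection. By Gromov compactness in a closed surface finitely covering $\Sigma$, each tuple of closed geodesics bounds finitely many $\Gamma$-orbits of rigid discs. So all counts are defined over $\Z$.

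A morphism from $\cL(\gamma,V)$ to $\cL(\gamma',V')$ is a $\Gamma$-invariant formal sum $\sum_x x\otimes f_x$. Here $x$ runs over the chords from axes $\ell\in\gamma$ to axes $m\in\gamma'$, and $f_x\in\Hom(V_\ell,V'_m)$. These are the usual Floer complexes on $\Sigma$, and they define $\Fuk(\Sigma)$. A balanced simple closed curve is Hamiltonian isotopic to its geodesic, so the category of \cite{Se,Ef} is equivalent to a full subcategory.

If $\Sigma$ has geodesic boundary, we take the full subcategory of the category of its double on the geodesics in $\Sigma$. Each component of the preimage of $\Sigma$ in $\bH$ is convex, so the polygons bounded by these geodesics stay in $\Sigma$. This is the compact Fukaya category with all weights equal to one, as in \cite{CR}.

\subsection{The lifted category}
To define $\cE$, add the axes as objects. Use $C(\ell,m)$ between axes, \eqref{eq:sum} from axes to branes, and zero from branes to axes. A given chord is a corner of only finitely many rigid discs with a given tuple of closed geodesics as boundary labels. So the operations are finite sums, and the $A_\infty$-relations hold as usual. Axes have no units, and none are used. Summing over $\Gamma$-translates gives \eqref{eq:coinv}.

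The maps that compare different Floer data or Hamiltonian isotopic curves, and the homotopies that express unitality, also count discs satisfying an energy bound of the form \eqref{eq:GB}. They therefore lift to $\bH$. With transverse curves and no perturbation, rigid discs are convex polygons \cite[\S13]{S08}. This gives (F2), and (F1) for distinct lines. With a small push-off by a periodic Morse function, $C(\ell,\ell)$ is the compactly supported Morse complex of $\ell$. The product in (F1) then counts a single thin triangle between $\ell$, its push-off and $m$. Finally, (F3) is the usual unitality and Poincar\'e duality of Floer cohomology for closed curves.

\end{document}
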